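\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}

\DeclareMathOperator{\Can}{Cancel}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}

\title[Random groups are cubulated exactly at densities $d<1/4$]{Random groups act freely and cocompactly on a CAT(0) cube complex exactly at densities $d<1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

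\begin{document}

\begin{abstract}
We prove that a random group in the Gromov density model at any density $d<1/4$ acts freely and cocompactly on a CAT(0) cube complex. In particular it is virtually special, is residually finite, and has the Haagerup property. Ollivier--Wise obtained such actions for $d<1/6$, while the work of Montee for $d<3/14$ and of Ashcroft for $d<1/4$ gave non-trivial actions. We also prove Property (T) at the critical density $d=1/4$, extending Oppenheim's theorem for $d>1/4$.
\end{abstract}

\maketitle

\section{Introduction}

A random group with few relators acts on a CAT(0) cube complex with trivial stabilizers, and a random group with many relators cannot act on one without fixing a point. This paper shows that in the Gromov density model one of these two extremes occurs at every density.

\begin{defn}
Fix a set $S$ of $n\geq 2$ generators and a \emph{density} $d\in(0,1)$. Draw $\lfloor(2n-1)^{d\ell}\rfloor$ cyclically reduced words of length $\ell$ in $S\cup S^{-1}$, uniformly and independently, and call this collection $R$. Then $G=\langle S\mid R\rangle$ is a \emph{random group at density $d$}. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $\ell\to\infty$.
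\end{defn}

Call an action \emph{non-trivial} if it has no global fixed point. The following statements are known to hold w.o.p.
\begin{itemize}
\item If $d<1/2$ then $G$ is infinite, torsion-free and hyperbolic, and if $d>1/2$ then $|G|\leq 2$ \cite{Gro,Oll04}.
\item If $d<1/6$ then $G$ acts freely and cocompactly on a CAT(0) cube complex (Ollivier--Wise \cite{OW}).
\item There is a non-trivial cocompact action on a CAT(0) cube complex if $d<1/5$ \cite{OW}, if $d<5/24$ (Mackay--Przytycki \cite{MP}), and if $d<3/14$ (Montee \cite{Mon}).
\item If $d>1/3$ then $G$ has Property (T) \cite{Zuk,KK,Ash23}.
\end{itemize}
Two preprints concern the value $1/4$. Ashcroft \cite{Ash22} gives, for $d<1/4$, an action with unbounded orbits on a finite dimensional CAT(0) cube complex. That action is built on a quotient of $G$, and it is not claimed to be proper or cocompact. Oppenheim \cite{Opp} proves Property (T) for $d>1/4$, and records the case $d=1/4$ as open. As far as we know, $1/6$ has remained the best bound for proper actions on cube complexes, for the Haagerup property, and for residual finiteness. We prove the following two theorems.

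\begin{thm}\label{thm:main}
Let $d<1/4$. Then w.o.p.\ a random group at density $d$ is virtually special, and acts freely and cocompactly on a CAT(0) cube complex.
\end{thm}

\begin{thm}\label{thm:T}
Let $d\geq 1/4$. Then w.o.p.\ a random group at density $d$ has Property (T).
\end{thm}

Here \emph{virtually special} means that some finite index subgroup is the fundamental group of a compact special cube complex. Hyperbolic groups of this kind are linear over $\Z$ and have separable quasiconvex subgroups \cite{HagW}. A proper cocompact action on a CAT(0) cube complex gives a proper affine isometric action on a Hilbert space, whereas Property (T) rules out non-trivial actions on CAT(0) cube complexes (see \cite{NR}). So we obtain a dichotomy with no exceptional density.

\begin{cor}
Let $G$ be a random group at density $d$.
\begin{enumerate}
\item If $d<1/4$, then w.o.p.\ $G$ has the Haagerup property, is residually finite and linear over $\Z$, and all its quasiconvex subgroups are separable.
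\item If $d\geq1/4$, then w.o.p.\ $G$ has no non-trivial action on a CAT(0) cube complex.
\end{enumerate}
\end{cor}

In particular the Haagerup property and Property (T) have the same threshold. This answers a question in \cite{Ash22}, which goes back to \cite[IV.c]{Oll05}. Our proofs do not rely on the results of \cite{Ash22} or \cite{Opp}.

As in \cite{OW,MP,Mon}, we build walls in the Cayley complex $X$ and apply Sageev's construction \cite{Sag95}. The walls of Ollivier--Wise join antipodal edges in each 2-cell. Above density $1/5$ such a wall can leave a 2-cell $C$, turn sharply in a cluster of heavily overlapping 2-cells, and come back to $C$. Mackay--Przytycki and Montee organize these clusters into \emph{tiles}, and reroute the walls inside each tile so that they never come back. The size of the tiles is unbounded as $d\to1/4$, and the rerouting has only been shown to work for small tiles.

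We allow the wall to come back. In order to separate $X$, a wall only has to meet the boundary of each 2-cell an even number of times. If two edges of $C$ are already joined by a piece of wall running outside $C$, then neither of them has to be continued across $C$. We set such edges aside and pair the remaining ones antipodally among themselves. For this rule to make sense, the 2-cells through which a wall returns to $C$ must be treated before $C$. We show that these 2-cells lie in a canonical tile $T(C)$, and that inclusion of tiles is a partial order on the 2-cells of $X$. No case analysis of tiles is needed.

We do not prove that the action on the resulting cube complex is proper. Instead we show that its cell stabilizers are virtually free, and apply the theorem of Groves--Manning \cite{GM} on improper actions, which rests on the work of Agol \cite{Agol} and Wise \cite{Wise}. Duong \cite{Duong} previously used the same theorem to show that random groups in the square model are virtually special at densities below $1/3$.

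The proof of Theorem \ref{thm:T} shares two ingredients with \cite{Opp}: harmonic cocycles, and the statistics of adjacent subwords of length about $\ell/4$ in the relators. At $d=1/4$ there are no longer exponentially more relators than such words. We gain a factor of $\ell$ from the cyclic shifts of each relator, whose contributions form martingales. We also replace spectral estimates by Grothendieck's inequality, as Gu\'edon--Vershynin \cite{GV} do for sparse random graphs.

\subsection{Organization}
Section \ref{sec:background} collects the isoperimetric inequalities and fixes constants. Tiles are built in Section \ref{sec:tiles} and walls in Section \ref{sec:walls}. Section \ref{sec:trees} shows that the walls are quasi-isometrically embedded trees, and Section \ref{sec:cubulation} proves Theorem \ref{thm:main}. Section \ref{sec:critical} proves Theorem \ref{thm:T} and can be read on its own.

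\section{Background and Definitions}\label{sec:background}

Until the end of Section \ref{sec:cubulation} we fix $d<1/4$. Let $X$ be the Cayley complex of $G$, that is, the universal cover of the presentation complex. If $\ell$ is odd, subdivide each edge in two. Every 2-cell then has the same even number $L\in\{\ell,2\ell\}$ of edges. The complex $X$ is locally finite, and $G$ acts freely on its cells with finitely many orbits. Edges have length $1$, and $|x,y|$ denotes distance in $X^{(1)}$. A \emph{midpoint} is the midpoint of an edge; it divides that edge into two \emph{half-edges}.

All chains have coefficients in $\Z/2\Z$. Thus a finite set $Z$ of 2-cells is a 2-chain, with boundary $\partial Z$, and a path determines a 1-chain.

\begin{prop}\label{prop:basic}
There is $\delta$, independent of $\ell$, such that w.o.p.:
\begin{enumerate}
\item $G$ is torsion-free and $X^{(1)}$ is $\delta L$-hyperbolic;
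\item every closed edge path of length $t$ bounds a disc diagram with at most $2t/L$ 2-cells;
\item the boundary path of every 2-cell is embedded, and the intersection of any two 2-cells is empty or connected.
\end{enumerate}
\end{prop}

For (1) see \cite{Gro,Oll04,Oll07}. Part (2) follows from the inequality $|\partial D|\geq(1-2d-\varepsilon)L|D|$ for reduced diagrams \cite[Theorem 2]{Oll07}. For (3) see \cite[Corollary 1.11]{OW} and \cite[Section 2]{MP}.

\begin{defn}
Let $Y$ be a finite set of 2-cells of $X$, of cardinality $|Y|$. For an edge $e$, let $\deg_Y(e)$ be the number of 2-cells of $Y$ containing $e$. The edge is \emph{free in $Y$} if $\deg_Y(e)=1$, and then we also call its two halves free in $Y$. The \emph{cancellation} of $Y$ is
\[
\Can(Y)=\sum_{e\,:\,\deg_Y(e)\geq1}(\deg_Y(e)-1).
\]
\end{defn}

If $C\in Y'\subset Y$, then an edge of $C$ which is free in $Y$ is also free in $Y'$. We will use this repeatedly.

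\begin{prop}[{\cite[Theorem 1.5]{Odr}; see \cite[Section 2]{MP}}]\label{prop:IPI}
For all $K$ and $\varepsilon>0$, w.o.p.\ every set $Y$ of at most $K$ 2-cells of $X$ satisfies
\[
\Can(Y)\leq(d+\varepsilon)L|Y|.
\]
\end{prop}

Odrzyg\'o\'zd\'z's theorem applies to complexes assembled from boundedly many 2-cells by gluing along boundedly many paths. As observed in \cite{MP}, Proposition \ref{prop:basic}(3) shows that $K(K-1)/2$ paths suffice for a union of at most $K$ 2-cells of $X$. This gives the form stated above.

Put $\eta=\frac14-d$. The next statement is the only consequence of Proposition \ref{prop:IPI} that we need.

\begin{cor}\label{cor:free}
For every $K$, w.o.p.\ every set $Y$ of at most $K$ 2-cells has at least $(\frac12+\eta)L|Y|$ free edges.
\end{cor}

\begin{proof}
We have $\sum_e\deg_Y(e)=L|Y|$, and the edges of degree at least $2$ contribute at most $2\Can(Y)$ to this sum. Taking $\varepsilon=\eta/2$, the number of free edges is at least $(1-2d-\eta)L|Y|=(\frac12+\eta)L|Y|$.
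\end{proof}

We also use the local-to-global principle for quasi-geodesics, in the following discrete form.

\begin{prop}[{see \cite[Chapter 3, Theorem 1.4]{CDP}}]\label{prop:localglobal}
Given $\delta$ and $\eta>0$, there are $N_0$ and $\lambda\geq1$ with the following property. Let $x_0,\dots,x_k$ be points of a $\delta$-hyperbolic geodesic space with $|x_{i-1},x_i|\leq1$ for all $i$, and with $|x_i,x_j|\geq\eta|i-j|$ whenever $|i-j|\leq N_0$. Then $|x_0,x_k|\geq k/\lambda-\lambda$.
\end{prop}

Now fix integers
\[
M\geq\frac1{2\eta},\qquad N\geq\max\{N_0,\lambda^2,2\},\qquad K=N(M+2)+1 .
\]
None of them depends on $\ell$. Through Section \ref{sec:cubulation} we work with one presentation satisfying the conclusions of Proposition \ref{prop:basic}, and of Corollary \ref{cor:free} for this $K$. Randomness plays no further role there.

\section{Building Rooted Tiles}\label{sec:tiles}

\begin{defn}
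A 2-cell $C\in Y$ is \emph{exposed in $Y$} if more than $L/2$ of its edges are free in $Y$. A \emph{tile rooted at $C$} is a set $Y$ of at most $K$ 2-cells such that $C\in Y$ and no 2-cell other than $C$ is exposed in $Y$.
\end{defn}

\begin{ex}\label{ex:three}
The set $\{C\}$ is a tile rooted at $C$. Next, suppose that $C_1$ and $C_2$ share at least $2L/5$ edges, and that each of them shares at least $L/10$ further edges with a third 2-cell $C$. Then $\{C,C_1,C_2\}$ is a tile rooted at $C$. This is the configuration in which the antipodal walls of \cite{OW} intersect themselves when $d>1/5$.
\end{ex}

\begin{remark}
A rooted tile $Y$ satisfies $\Can(Y)\geq\frac L4(|Y|-1)$, the inequality that defines the potiles of \cite{Mon}. The difference is that we impose a condition on each individual 2-cell other than the root. This makes rooted tiles stable under unions.
\end{remark}

\begin{lemma}\label{lem:tilesize}
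If $Y$ is a tile rooted at $C$, then $|Y|\leq M$ and $C$ is exposed in $Y$.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:free}, the number of edges of $C$ that are free in $Y$ is at least
\[
\Big(\frac12+\eta\Big)L|Y|-\frac L2(|Y|-1)=\frac L2+\eta L|Y|.
\]
So $C$ is exposed. Since $C$ has only $L$ edges, $|Y|\leq1/(2\eta)$.
\end{proof}

\begin{prop}\label{prop:tiles}
For each 2-cell $C$ there is a tile $T(C)$ rooted at $C$ that contains every tile rooted at $C$. Write $T^-(C)=T(C)-\{C\}$. Then:
\begin{enumerate}
\item $T(gC)=gT(C)$ for all $g\in G$;
\item if $C'\in T^-(C)$, then $T(C')\subset T^-(C)$, and so $|T(C')|<|T(C)|$.
\end{enumerate}
\end{prop}

\begin{proof}
A 2-cell that belongs to a set and is not exposed in it is not exposed in any larger set. The union of two tiles rooted at $C$ has at most $2M\leq K$ elements, so it is again a tile rooted at $C$. Hence a tile rooted at $C$ of maximal cardinality contains all the others. This defines $T(C)$, and (1) is clear.

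Let $C'\in T^-(C)$ and put $Y=T(C)\cup T(C')$, so that $|Y|\leq K$. Every element of $Y-\{C\}$ lies in $T^-(C)$ or in $T^-(C')$, and so is not exposed in $Y$. Thus $Y$ is a tile rooted at $C$, which gives $T(C')\subset T(C)$. If $C$ belonged to $T(C')$, then it would not be exposed in $T(C')$, and hence not in $T(C)$. This contradicts Lemma \ref{lem:tilesize}.
\end{proof}

\section{Building Walls}\label{sec:walls}

\subsection{The Wall Construction}
We equip each 2-cell $C$ with a family of \emph{chords}. A chord of $C$ is an abstract edge joining two distinct midpoints on $\partial C$. Chords of different 2-cells are regarded as different, even if they have the same endpoints.

\begin{construction}[Chords]\label{con:chords}
We use induction on $|T(C)|$. By Proposition \ref{prop:tiles}(2), when we reach $C$ all the 2-cells of $T^-(C)$ already have their chords.

\smallskip
\noindent\emph{Step 1 (Classes).} Call two midpoints on $\partial C$ equivalent if they are equal or are joined by a sequence of chords of 2-cells in $T^-(C)$. The equivalence classes are the \emph{$C$-classes}.

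\smallskip
\noindent\emph{Step 2 (Marked points).} Choose one midpoint from each $C$-class of odd cardinality. These are the \emph{marked points of $C$}. Since $L$ is even, there is an even number of them. List them as $y_1,\dots,y_{2p}$ in cyclic order around $\partial C$.

\smallskip
\noindent\emph{Step 3 (Chords).} For $1\leq j\leq p$, join $y_j$ to $y_{j+p}$ by a chord of $C$.

\smallskip
We make the choices in Step 2 for one 2-cell in each $G$-orbit and translate them. This is consistent by Proposition \ref{prop:tiles}(1), and because $G$ acts freely on 2-cells.
\end{construction}

\begin{defn}
Consider the graph whose vertices are all the midpoints of $X$ and whose edges are all the chords. A \emph{wall} is a connected component $\Gamma$ of this graph. We write $V(\Gamma)$ for its vertex set and $|x,y|_\Gamma$ for its path metric.
\end{defn}

The walls are locally finite graphs, and $G$ permutes them. If $T(C)=\{C\}$, then the chords of $C$ join antipodal midpoints, as in \cite{OW}. In Example \ref{ex:three}, two midpoints of $C$ may form a $C$-class by way of a chord of $C_1$ and a chord of $C_2$. In that case no chord of $C$ ends at either of them.

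\subsection{Balance and Parity}
The two arcs into which a chord divides $\partial C$ need not have equal length. The next lemma compensates for this, and takes the place of the balance condition of \cite{MP,Mon}.

\begin{lemma}\label{lem:balance}
Every 2-cell $C$ has a chord. If $\beta$ is either of the two arcs of $\partial C$ between the endpoints of a chord of $C$, then the half-edges of $\beta$ that are free in $T(C)$ have total length at most $L/2$.
\end{lemma}

\begin{proof}
An edge of $C$ that is free in $T(C)$ lies in no 2-cell of $T^-(C)$. Its midpoint is therefore a $C$-class by itself, and is marked. Such edges exist by Lemma \ref{lem:tilesize}, so $p\geq1$. The arc $\beta$ has marked endpoints and has $p-1$ marked points in its interior. So the edges with marked midpoint meet $\beta$ in total length $p$, and $2p\leq L$.
\end{proof}

A chord \emph{leaves} a set $V$ of midpoints if exactly one of its endpoints is in $V$.

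\begin{lemma}\label{lem:parity}
Let $V$ be a set of midpoints and $C$ a 2-cell. Suppose that no chord of a 2-cell in $T^-(C)$ leaves $V$. Then $|V\cap\partial C|$ has the same parity as the number of chords of $C$ that leave $V$.
\end{lemma}

\begin{proof}
By hypothesis $V\cap\partial C$ is a union of $C$-classes. Its parity is that of the number of odd classes it contains, which is the number of marked points of $C$ in $V$. The chords of $C$ form a perfect matching of the marked points, and the lemma follows.
\end{proof}

\begin{cor}\label{cor:separate}
For each wall $\Gamma$ there is a unique partition of $X^{(0)}$ into two non-empty sets such that an edge joins the two sets exactly when its midpoint lies in $V(\Gamma)$.
\end{cor}

\begin{proof}
No chord leaves $V(\Gamma)$. By Lemma \ref{lem:parity}, the boundary of every 2-cell meets $V(\Gamma)$ an even number of times. Since $X$ is simply connected, every closed edge path passes through $V(\Gamma)$ an even number of times. Now sort the vertices by the parity of the number of passes made by a path from a base vertex.
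\end{proof}

\section{Walls are Quasi-isometrically Embedded Trees}\label{sec:trees}

A \emph{wall path} of length $k$ is a sequence $x_0,c_1,x_1,\dots,c_k,x_k$, where $c_i$ is a chord with endpoints $x_{i-1}$ and $x_i$, and $c_i\neq c_{i+1}$. It is \emph{non-repeating} if its chords belong to pairwise distinct 2-cells. We first study short non-repeating wall paths, and then show that every short wall path is non-repeating.

\begin{lemma}\label{lem:key}
Consider a non-repeating wall path from $x_0$ to $x_k$ through the 2-cells $C_1,\dots,C_k$, where $1\leq k\leq N$. Let $\gamma$ be a path of half-edges from $x_0$ to $x_k$, possibly constant, of length at most $kL/2$. Then there is a set $Y\supset\{C_1,\dots,C_k\}$ of at most $K-1$ 2-cells with the following property. For every $C\in Y$, the half-edges of $C$ that are free in $Y$ and not traversed by $\gamma$ have total length at most $L/2$.
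\end{lemma}

\begin{proof}
Choose an arc $\alpha_i'\subset\partial C_i$ from $x_{i-1}$ to $x_i$ of length at most $L/2$. After cyclically removing backtracks, the loop $\alpha'_1\cdots\alpha'_k\gamma^{-1}$ is either constant or a closed edge path of length at most $NL$. By Proposition \ref{prop:basic}(2), there is a set $Z'$ of at most $2N$ 2-cells with $\partial Z'=\gamma+\sum_i\alpha_i'$, as chains of half-edges.

Let $\alpha_i=\alpha_i'$ if $C_i\notin Z'$, and let $\alpha_i$ be the complementary arc $\partial C_i+\alpha_i'$ if $C_i\in Z'$. With $Z=Z'-\{C_1,\dots,C_k\}$ we get
\begin{equation}\label{eq:chain}
\sum_{i=1}^k\alpha_i+\sum_{D\in Z}\partial D=\gamma .
\end{equation}
Define
\[
Y=Z\cup T(C_1)\cup\dots\cup T(C_k).
\]
Then $|Y|\leq2N+NM=K-1$. The terms on the left of \eqref{eq:chain} lie on pairwise distinct 2-cells of $Y$. If a half-edge occurs in one of these terms and is not traversed by $\gamma$, then it occurs in a second term, and so it is not free in $Y$. We now check the conclusion for each $C\in Y$.

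\smallskip
\noindent\textsc{Case} 1: $C\in Z$. Every half-edge of $C$ that is free in $Y$ is traversed by $\gamma$.

\smallskip
\noindent\textsc{Case} 2: $C=C_i$. A half-edge of $C_i$ that is free in $Y$ and not traversed by $\gamma$ lies in the arc complementary to $\alpha_i$. It is also free in $T(C_i)$. By Lemma \ref{lem:balance}, such half-edges have total length at most $L/2$.

\smallskip
\noindent\textsc{Case} 3: $C\in T^-(C_i)$ for some $i$. Then $C$ is not exposed in $T(C_i)$, so it is not exposed in $Y$.
\end{proof}

\begin{prop}\label{prop:nonrepeating}
Consider a non-repeating wall path from $x_0$ to $x_k$ through $C_1,\dots,C_k$, where $1\leq k\leq N$.
\begin{enumerate}
\item We have $|x_0,x_k|\geq\eta Lk$.
\item If $x_0$ and $x_k$ both lie on a 2-cell $C_0\notin\{C_1,\dots,C_k\}$, then $C_1,\dots,C_k$ all belong to $T^-(C_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $|x_{i-1},x_i|\leq L/2$, we may apply Lemma \ref{lem:key} with $\gamma$ a geodesic. The resulting set $Y$ has at most $\frac L2|Y|+|x_0,x_k|$ free edges. Corollary \ref{cor:free} gives $|x_0,x_k|\geq\eta L|Y|\geq\eta Lk$.

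(2) Apply Lemma \ref{lem:key} with $\gamma$ an arc of $\partial C_0$ of length at most $L/2$. Put $Y'=Y\cup\{C_0\}$, so that $|Y'|\leq K$, and let $C\in Y'-\{C_0\}$. An edge of $C$ that is free in $Y'$ is free in $Y$. It does not lie on $C_0$, so $\gamma$ traverses neither of its halves. Hence $C$ is not exposed in $Y'$. This shows that $Y'$ is a tile rooted at $C_0$, and so $Y'\subset T(C_0)$.
\end{proof}

Part (2) says that any short return to $C_0$ was already taken into account when the chords of $C_0$ were chosen.

\begin{lemma}\label{lem:norepeat}
Every wall path of length at most $N$ is non-repeating.
\end{lemma}

\begin{proof}
Take a shortest counterexample, and call its chords $c_0,c_1,\dots,c_{k+1}$. Then $c_0$ and $c_{k+1}$ belong to the same 2-cell $C_0$, while $c_1,\dots,c_k$ belong to pairwise distinct 2-cells different from $C_0$. Distinct chords of $C_0$ have no common endpoint, so $k\geq1$.

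Let $x_0$ and $x_k$ be the endpoints of the subpath $c_1,\dots,c_k$. They are endpoints of $c_0$ and $c_{k+1}$ respectively, so both are marked points of $C_0$. By Proposition \ref{prop:nonrepeating}(2) they lie in the same $C_0$-class. A class contains at most one marked point, so $x_0=x_k$. This contradicts Proposition \ref{prop:nonrepeating}(1).
\end{proof}

\begin{thm}\label{thm:trees}
Every wall $\Gamma$ is a tree, and for all $x,y\in V(\Gamma)$,
\[
L\Big(\frac{|x,y|_\Gamma}{\lambda}-\lambda\Big)\leq|x,y|\leq\frac L2\,|x,y|_\Gamma .
\]
The subgroup $\Stab(\Gamma)$ is quasiconvex and has finitely many orbits on $V(\Gamma)$. There are finitely many $G$-orbits of walls.
\end{thm}

\begin{proof}
Let $x_0,\dots,x_k$ be the vertices of a wall path of any length $k\geq1$. We have $|x_{i-1},x_i|\leq L/2$. By Lemma \ref{lem:norepeat} and Proposition \ref{prop:nonrepeating}(1), we have $|x_i,x_j|\geq\eta L|i-j|$ whenever $|i-j|\leq N$. Proposition \ref{prop:localglobal}, applied after dividing the metric by $L$, gives $|x_0,x_k|\geq L(k/\lambda-\lambda)$. In particular $x_0\neq x_k$: use the local bound if $k\leq N$, and the global bound if $k>N\geq\lambda^2$. So $\Gamma$ is a tree, and the displayed inequalities hold.

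Each midpoint lies in exactly one wall, and there are finitely many $G$-orbits of midpoints. Hence there are finitely many orbits of walls. Moreover, if $x$ and $gx$ both lie in $V(\Gamma)$, then $g\in\Stab(\Gamma)$. So $\Stab(\Gamma)$ acts on the locally finite tree $\Gamma$ with trivial vertex stabilizers and finitely many orbits of vertices. It is therefore finitely generated and quasi-isometrically embedded in the hyperbolic group $G$, and hence quasiconvex.
\end{proof}

\section{A Free Action on a CAT(0) Cube Complex}\label{sec:cubulation}

\subsection{The Dual Cube Complex}
A \emph{cut} is a partition of $X^{(0)}$ into two non-empty sets, called its \emph{halfspaces}. The edges joining the two halfspaces are \emph{dual} to the cut. We call a cut \emph{quasiconvex} if its stabilizer is quasiconvex in $G$ and has finitely many orbits of dual edges.

Let $\W$ be a union of finitely many $G$-orbits of quasiconvex cuts. Each edge is dual to only finitely many of them. Sageev's construction \cite{Sag95}, in the form given in \cite{Nica}, produces a CAT(0) cube complex $\CC(\W)$ with an action of $G$. A vertex $v$ of $\CC(\W)$ is a choice of a halfspace $v(W)$ for every $W\in\W$, such that any two chosen halfspaces intersect and each $y\in X^{(0)}$ lies in all but finitely many of them. The combinatorial distance between two vertices is the number of cuts on which they differ. The hyperplanes of $\CC(\W)$ are in equivariant bijection with $\W$.

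\begin{thm}[{\cite[Theorem 3.1]{Sag97}; see \cite[Section 7]{HruW}}]\label{thm:sageev}
For $\W$ as above, the hyperbolic group $G$ acts cocompactly on $\CC(\W)$.
\end{thm}

This does not require the halfspaces to be deep. The proof uses only that crossing cuts have dual edges at bounded distance from each other, and that finitely many uniformly quasiconvex subsets of a hyperbolic space which are pairwise close all meet a ball of bounded radius.

\begin{thm}[{\cite[Theorems A and D]{GM}}]\label{thm:GM}
Let a hyperbolic group act cocompactly on a CAT(0) cube complex.
\begin{enumerate}
\item If all hyperplane stabilizers are quasiconvex, then so are all cell stabilizers.
\item If all cell stabilizers are quasiconvex and virtually special, then the group is virtually special.
\end{enumerate}
\end{thm}

From now on $\W$ is the set of cuts given by Corollary \ref{cor:separate}. Different walls give different cuts, and we identify each wall with its cut. By Theorem \ref{thm:trees}, $\W$ consists of finitely many orbits of quasiconvex cuts.

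\subsection{Stabilizers are Virtually Free}
We begin with an elementary fact about paths that stay close to a tree.

\begin{lemma}\label{lem:neartree}
For all $\mu\geq1$ and $\rho\geq0$ there is $\rho'$ with the following property. Let $\Theta$ be a tree and $f\colon V(\Theta)\to X^{(1)}$ a map with
\[
|x,y|_\Theta/\mu-\mu\leq|f(x),f(y)|\leq\mu|x,y|_\Theta\qquad\text{for all }x,y\in V(\Theta).
\]
Let $z$ be a vertex on the geodesic of $\Theta$ from $x$ to $y$. Then every path in $X^{(1)}$ from $f(x)$ to $f(y)$ that stays within $\rho$ of the image of $f$ passes within $\rho'$ of $f(z)$.
\end{lemma}

\begin{proof}
Choose points $f(x)=p_0,p_1,\dots,p_k=f(y)$ on the path, with $k\geq 1$ and $|p_j,p_{j+1}|\leq1$. Choose vertices $x=x_0,x_1,\dots,x_k=y$ of $\Theta$ with $|f(x_j),p_j|\leq\rho$. Then $|x_j,x_{j+1}|_\Theta\leq\mu(2\rho+1+\mu)$. Since $\Theta$ is a tree, $z$ lies between $x_j$ and $x_{j+1}$ for some $j$. Hence $|f(z),p_j|\leq\rho+\mu^2(2\rho+1+\mu)$.
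\end{proof}

\begin{prop}\label{prop:stabilizers}
A quasiconvex subgroup $H\leq G$ that fixes a vertex $v$ of $\CC(\W)$ is virtually free.
\end{prop}

\begin{proof}
Since $H$ is finitely generated, there is a connected $H$-invariant subgraph $\Sigma\subset X^{(1)}$ on which $H$ acts cocompactly. With its path metric, $\Sigma$ is quasi-isometric to $H$. By quasiconvexity, its inclusion into $X^{(1)}$ is a quasi-isometric embedding. We will show that $\Sigma$ is quasi-isometric to a tree. The constants in this proof may depend on $X$, $v$ and $\Sigma$.

\begin{claim}\label{claim:shallow}
There is $\rho$ such that, for every wall $\Gamma$, each vertex of $\Sigma$ outside the halfspace $v(\Gamma)$ is within $\rho$ of $V(\Gamma)$.
\end{claim}

\begin{proof}
For each vertex $y$, only finitely many walls $\Gamma$ satisfy $y\notin v(\Gamma)$. As $H$ fixes $v$ and acts cocompactly on $\Sigma$, the pairs $(y,\Gamma)$ with $y\in\Sigma^{(0)}$ and $y\notin v(\Gamma)$ form finitely many $H$-orbits. The distance from $y$ to $V(\Gamma)$ is constant on each orbit.
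\end{proof}

\begin{claim}\label{claim:filling}
There is $\sigma$ with the following property. If $\gamma$ is a closed edge path in $\Sigma$ and $Z$ is a finite set of 2-cells of $X$ with $\partial Z=\gamma$, then every 2-cell of $Z$ has a boundary point within $\sigma$ of $\gamma$.
\end{claim}

\begin{proof}
Let $D\in Z$. Among the 2-cells $C\in Z$ with $D\in T(C)$, choose one with $|T(C)|$ maximal. By Proposition \ref{prop:tiles}(2),
\begin{equation}\label{eq:maximal}
C\notin T^-(C')\qquad\text{for all }C'\in Z.
\end{equation}
The tiles $T(C)$ are finite and fall into finitely many $G$-orbits, so their diameters in $X^{(1)}$ are uniformly bounded. It therefore suffices to bound the distance from $\partial C$ to $\gamma$.

By Lemma \ref{lem:balance}, $C$ has a chord $c$. Let $\Gamma$ be the wall containing $c$. Deleting $c$ divides the tree $\Gamma$ into two subtrees, with vertex sets $V_1$ and $V_2$, and $c$ is the only chord that leaves $V_1$. By \eqref{eq:maximal}, Lemma \ref{lem:parity} applies to $V_1$ and every $C'\in Z$. It shows that $|V_1\cap\partial C'|$ is odd for $C'=C$ and even for all other $C'\in Z$. Summing over $Z$, we find that $\gamma$ passes through $V_1$ an odd number of times.

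As we go around $\gamma$, its passes through $V(\Gamma)$ alternately exit and enter $v(\Gamma)$. Pair each exit with the next entry. Since the number of passes through $V_1$ is odd, some pair consists of one pass through $V_1$ and one through $V_2$. The part of $\gamma$ from that exit to that entry has all its vertices outside $v(\Gamma)$. By Claim \ref{claim:shallow}, it stays within $\rho+1$ of $V(\Gamma)$. The geodesic of $\Gamma$ between its endpoints contains $c$. So by Theorem \ref{thm:trees} and Lemma \ref{lem:neartree}, $\gamma$ passes within a uniformly bounded distance of an endpoint of $c$, which lies on $\partial C$.
\end{proof}

\begin{claim}\label{claim:bottleneck}
There is $\Delta$ with the following property. If $\alpha$ is a geodesic of $\Sigma$ between vertices $x$ and $y$, and $z$ is a vertex of $\alpha$, then every edge path $\beta$ in $\Sigma$ from $x$ to $y$ passes within $\Sigma$-distance $\Delta$ of $z$.
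\end{claim}

\begin{proof}
We may assume $x\neq y$. Since $X$ is simply connected, $\alpha+\beta=\partial Z$ for some finite set $Z$ of 2-cells. Put $\sigma'=\sigma+L$. By Claim \ref{claim:filling} we can write $Z=Z_\alpha\sqcup Z_\beta$, where the boundaries of the 2-cells in $Z_\alpha$ lie in the $\sigma'$-neighborhood of $\alpha$, and those in $Z_\beta$ lie in the $\sigma'$-neighborhood of $\beta$. The 1-chain
\[
\alpha+\partial Z_\alpha=\beta+\partial Z_\beta
\]
is supported in both neighborhoods. Its boundary is $x+y$, so its support contains a path from $x$ to $y$. Apply Lemma \ref{lem:neartree} to this path with $\Theta=\alpha$; the constant $\mu$ depends only on the inclusion $\Sigma\to X^{(1)}$. The path passes within a bounded distance of $z$, and it lies within $\sigma'$ of $\beta$. So the distance from $z$ to $\beta$ is uniformly bounded in $X^{(1)}$, and hence also in $\Sigma$.
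\end{proof}

Manning's bottleneck criterion \cite[Theorem 4.6]{Man} states that a geodesic space is quasi-isometric to a tree provided that any two points have a metric midpoint which lies uniformly close to every path joining them. By Claim \ref{claim:bottleneck}, this holds for $\Sigma$. Thus $H$ is a finitely generated group quasi-isometric to a tree, and such a group is virtually free (see \cite[Chapter 7]{GdlH}).
\end{proof}

\subsection{From an Improper Action to a Free One}
The following lemma is well known. We include the argument for completeness.

\begin{lemma}\label{lem:finiteindex}
If a finite index subgroup $G_0\leq G$ acts freely and cocompactly on a CAT(0) cube complex $Q$, then $G$ also acts freely and cocompactly on a CAT(0) cube complex.
\end{lemma}

\begin{proof}
Choose a $G_0$-equivariant map $f\colon X^{(0)}\to Q^{(0)}$. It is a quasi-isometry. Each hyperplane $\mathfrak h$ of $Q$ that separates two points in the image of $f$ pulls back to a cut $W_{\mathfrak h}$. The endpoints of the edges dual to $W_{\mathfrak h}$ are mapped uniformly close to $\mathfrak h$. In particular, only boundedly many hyperplanes give the same cut.

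The group $\Stab_{G_0}(\mathfrak h)$ acts cocompactly on the convex set $\mathfrak h$. So it is quasiconvex, and it has finitely many orbits of edges dual to $W_{\mathfrak h}$. Since $G$ acts freely on edges, it has finite index in $\Stab_G(W_{\mathfrak h})$. Hence $W_{\mathfrak h}$ is a quasiconvex cut.

Let $\W'$ be the set of all $G$-translates of these cuts. It consists of finitely many orbits, so $G$ acts cocompactly on $\CC(\W')$ by Theorem \ref{thm:sageev}. Fix $y\in X^{(0)}$. As $g$ leaves finite subsets of $G$, the number of hyperplanes separating $f(y)$ from $f(gy)$ tends to infinity. So does the number of cuts in $\W'$ separating $y$ from $gy$. The action on $\CC(\W')$ is therefore proper, and it is free because $G$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assumptions made at the end of Section \ref{sec:background} hold w.o.p. By Theorems \ref{thm:trees} and \ref{thm:sageev}, $G$ acts cocompactly on $\CC(\W)$ with quasiconvex hyperplane stabilizers. By Theorem \ref{thm:GM}(1), every cell stabilizer is quasiconvex. It has a finite index subgroup fixing a vertex, so it is virtually free by Proposition \ref{prop:stabilizers}. Finitely generated virtually free groups are virtually special, so Theorem \ref{thm:GM}(2) shows that $G$ is virtually special. In particular, a finite index subgroup of $G$ acts freely and cocompactly on a CAT(0) cube complex, and Lemma \ref{lem:finiteindex} completes the proof.
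\end{proof}

\section{Property (T) at the Critical Density}\label{sec:critical}

Put $q=2n-1\geq3$. Theorem \ref{thm:T} follows from a stronger statement, which allows somewhat fewer relators than density $1/4$ provides.

\begin{thm}\label{thm:Tstrong}
Let $R$ consist of $m=m(\ell)$ independent, uniformly random cyclically reduced words of length $\ell$, where
\[
m\geq10^7n^3\,\frac{q^{\ell/4}}{\ell}
\]
for all large $\ell$. Then w.o.p.\ $G=\langle S\mid R\rangle$ has Property (T).
\end{thm}

We use two classical results. Recall that a \emph{cocycle} for an orthogonal representation $\pi$ of $G$ on a real Hilbert space $\mathcal H$ is a map $b\colon G\to\mathcal H$ with $b(gh)=b(g)+\pi(g)b(h)$.

\begin{thm}[{\cite{Sha}; see also \cite{Oza}}]\label{thm:shalom}
If a group generated by the finite set $S$ does not have Property (T), then some orthogonal representation of it has a non-zero cocycle $b$ which is \emph{harmonic}, meaning that $\sum_s b(s)=0$, where $s$ runs over the formal letters of $S\cup S^{-1}$.
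\end{thm}

\begin{thm}[{Grothendieck's inequality; see \cite{Kri} for the constant}]\label{thm:grothendieck}
Let $(B_{ij})$ be a finite real matrix, and let $f_i,g_j$ be vectors in the unit ball of a real Hilbert space. Then
\[
\Big|\sum_{i,j}B_{ij}\langle f_i,g_j\rangle\Big|\leq2\max_{x_i,y_j\in\{\pm1\}}\sum_{i,j}B_{ij}x_iy_j .
\]
\end{thm}

\subsection{Subwords of the Relators}
Let $\Omega_j$ be the set of reduced words of length $j$, so that $|\Omega_j|=2nq^{j-1}$. The letters of a relator $r=s_1\cdots s_\ell$ are indexed modulo $\ell$. For $h\colon\Omega_{k+1}\to\R$ define
\[
\Phi_h(r)=\sum_{i=1}^{\ell}h(s_i\cdots s_{i+k}),\qquad\Av(h)=\frac1{m\ell}\sum_{r\in R}\Phi_h(r).
\]
For $k\geq1$, the \emph{centering} of $h$ is the function on $\Omega_{k+1}$ given by
\[
h^\circ(ws)=h(ws)-\frac1q\sum_{s'}h(ws'),
\]
where $w\in\Omega_k$, and $s'$ runs over the $q$ letters for which $ws'$ is reduced.

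\begin{lemma}\label{lem:concentration}
Let $1\leq k\leq\ell/2$ and $h\colon\Omega_{k+1}\to[-1,1]$. Then for all $t>0$,
\[
\mathbb P\big(\Av(h^\circ)\geq8nq^{-\ell/2}+t\big)\leq\exp(-m\ell t^2/192).
\]
\end{lemma}

\begin{proof}
Let $\Phi=\Phi_{h^\circ}(r)$ for a single random relator $r$, and note that $|h^\circ|\leq2$.

We first bound the mean of $\Phi$. Let $P$ be the matrix indexed by letters with $P(s,s')=1/q$ if $s'\neq s^{-1}$, and $P(s,s^{-1})=0$. It is symmetric, it fixes the constant vectors, and its remaining $q$ eigenvalues are $\pm1/q$. Hence $|P^j(s,s')-\frac1{2n}|\leq q^{-j}$ and $\tr P^\ell\geq\frac12$. The probability that $r$ begins with a given reduced word $s_1\cdots s_{k+1}$ is
\[
q^{-k}P^{\ell-k}(s_{k+1},s_1)/\tr P^\ell .
\]
The function $h^\circ$ sums to zero over the $2nq^k$ elements of $\Omega_{k+1}$, and the law of $r$ is invariant under cyclic shifts. Therefore
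\begin{equation}\label{eq:mean}
|\E\Phi|\leq\ell\cdot8nq^{k-\ell}\leq\ell\cdot8nq^{-\ell/2}.
\end{equation}

Next we bound the fluctuations. For $j\leq\ell-k$ let $\Psi_j=\sum_{i=1}^jh^\circ(s_i\cdots s_{i+k})$. Suppose for the moment that $s_1\cdots s_\ell$ is uniform among all reduced words. Then the $i$th summand is determined by $s_1,\dots,s_{i+k}$, and has conditional mean zero given $s_1,\dots,s_{i+k-1}$. Applying Hoeffding's lemma to the summands one at a time gives $\E\cosh(\theta\Psi_j)\leq e^{2\theta^2\ell}$ for every real $\theta$.

A uniform reduced word is cyclically reduced with probability at least $1-1/q\geq2/3$. Since $\cosh-1$ is non-negative, for the random relator $r$ we obtain
\[
\E\cosh(\theta\Psi_j)\leq1+\tfrac32\big(e^{2\theta^2\ell}-1\big)\leq e^{3\theta^2\ell}.
\]
Now $\Phi$ is the sum of $\Psi_{\ell-k}$ and $k$ further terms. By shift invariance, the sum of those terms has the same law as $\Psi_k$; this is where we need $k\leq\ell-k$. The inequality $\cosh(a+b)\leq\frac12(\cosh2a+\cosh2b)$ then gives $\E\cosh(\theta\Phi)\leq e^{12\theta^2\ell}$. If $\Phi'$ is an independent copy of $\Phi$, Jensen's inequality and symmetry give
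\[
\E e^{\theta(\Phi-\E\Phi)}\leq\E\cosh\big(\theta(\Phi-\Phi')\big)\leq\E\cosh(2\theta\Phi)\leq e^{48\theta^2\ell}.
\]
The $m$ relators are independent. By \eqref{eq:mean} and Markov's inequality, the probability in the statement is at most $\exp(48\theta^2m\ell-\theta m\ell t)$ for every $\theta>0$. Take $\theta=t/96$.
\end{proof}

For $k\geq1$, write each word of $\Omega_{k+1}$ as $uv$, where $u$ has length $\lceil k/2\rceil$ and $v$ has length $\lfloor k/2\rfloor+1$. Call $h\colon\Omega_{k+1}\to\R$ \emph{split} if $h(uv)=\langle f(u),g(v)\rangle$ for some maps $f,g$ into the unit ball of a real Hilbert space. Put
\[
t_k=\sqrt{\frac{192\,(4nq^{k/2}+\ell)}{m\ell}},\qquad\varepsilon_k=2\big(8nq^{-\ell/2}+t_k\big).
\]

\begin{lemma}\label{lem:split}
W.o.p., for every $1\leq k\leq\ell/2$ and every split $h\colon\Omega_{k+1}\to\R$, we have $|\Av(h^\circ)|\leq\varepsilon_k$.
\end{lemma}

\begin{proof}
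Fix $k$. There are at most $2nq^{k/2}$ words $u$ and at most $2nq^{k/2}$ words $v$. So there are at most $2^{4nq^{k/2}}$ functions of the form $h(uv)=x_uy_v$ with $x_u,y_v\in\{\pm1\}$. By Lemma \ref{lem:concentration} with $t=t_k$, all of them satisfy $\Av(h^\circ)\leq\varepsilon_k/2$, except with probability at most $e^{-\ell}$. Hence w.o.p.\ this holds for all $k\leq\ell/2$ at once.

The map $h\mapsto\Av(h^\circ)$ is linear. So $\Av(h^\circ)=\sum_{u,v}B_{uv}h(uv)$ for a real matrix $B$ depending only on $R$ and $k$, where $B_{uv}=0$ if $uv$ is not reduced. Now apply Theorem \ref{thm:grothendieck} to $B$.
\end{proof}

\subsection{Harmonic Cocycles Vanish}

\begin{proof}[Proof of Theorem \ref{thm:Tstrong}]
Since $q\geq3$, we have $\sum_{1\leq k\leq\ell/2}q^{k/4}\leq5q^{\ell/8}$. The hypothesis on $m$ therefore gives, for large $\ell$,
\begin{equation}\label{eq:errors}
\sum_{1\leq k\leq\ell/2}\varepsilon_k\leq280\sqrt{\frac{nq^{\ell/4}}{m\ell}}+\frac{14\,\ell}{\sqrt m}+8n\ell q^{-\ell/2}<\frac1{6n}.
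\end{equation}
For each $s\in S$, the expected proportion of the letters of a relator that equal $s^{\pm1}$ is $1/n$, by symmetry. As $m\to\infty$, Chebyshev's inequality shows that w.o.p.\ each pair $s^{\pm1}$ accounts for a proportion at least $1/(2n)$ of all the letters in $R$. Assume this, together with \eqref{eq:errors} and the conclusion of Lemma \ref{lem:split}.

Suppose that $G$ does not have Property (T). Take $\pi$ and $b$ from Theorem \ref{thm:shalom}, scaled so that $\max_{s\in S}\|b(s)\|=1$. Note that $b(s^{-1})=-\pi(s)^{-1}b(s)$ has the same norm as $b(s)$. For $k\geq0$ define $h_k\colon\Omega_{k+1}\to\R$ and $a_k\in\R$ by
\[
h_k(s_0\cdots s_k)=\langle b(s_0),\pi(s_0\cdots s_{k-1})b(s_k)\rangle,\qquad a_k=\Av(h_k).
\]
In particular $h_0(s)=\|b(s)\|^2$, and so $a_0\geq1/(2n)$.

Let $k\geq1$. The function $h_k$ is split: if $u$ has first letter $s_0$ and $v=v's_k$, take $f(u)=\pi(u)^{-1}b(s_0)$ and $g(v)=\pi(v')b(s_k)$. Since $b$ is harmonic,
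\[
\sum_{s\neq s_{k-1}^{-1}}b(s)=-b(s_{k-1}^{-1})=\pi(s_{k-1})^{-1}b(s_{k-1}).
\]
It follows that $h_k^\circ(s_0\cdots s_k)=h_k(s_0\cdots s_k)-\frac1qh_{k-1}(s_0\cdots s_{k-1})$. Lemma \ref{lem:split} now gives $|a_k-a_{k-1}/q|\leq\varepsilon_k$ for $1\leq k\leq\ell/2$. As $a_0\geq0$, induction yields
\begin{equation}\label{eq:ak}
a_k\geq-\sum_{j=1}^kq^{j-k}\varepsilon_j\qquad(1\leq k\leq\ell/2).
\end{equation}

Finally we use the relations. For $r=s_1\cdots s_\ell\in R$ and $i\geq1$, put $\xi_i=\pi(s_1\cdots s_{i-1})b(s_i)$. Since $r=1$ in $G$, this sequence has period $\ell$, and $\xi_1+\dots+\xi_\ell=b(r)=0$. Moreover $\langle\xi_i,\xi_{i+k}\rangle=h_k(s_i\cdots s_{i+k})$. Expand $\|\xi_1+\dots+\xi_\ell\|^2=0$, group the terms by the cyclic distance between their indices, and average over $R$. The result is
\[
a_0+\sum_{1\leq k\leq\ell/2}\omega_ka_k=0,
\]
where $\omega_k=2$ for $k<\ell/2$, and $\omega_{\ell/2}=1$ if $\ell$ is even. By \eqref{eq:ak} and \eqref{eq:errors},
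\[
a_0\leq\frac{2q}{q-1}\sum_{1\leq j\leq\ell/2}\varepsilon_j\leq3\sum_{1\leq j\leq\ell/2}\varepsilon_j<\frac1{2n}.
\]
This contradicts $a_0\geq1/(2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
If $d\geq1/4$, then $m=\lfloor q^{d\ell}\rfloor$ satisfies the hypothesis of Theorem \ref{thm:Tstrong}.
\end{proof}

\end{document}
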